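\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cms}{\overline{\sM}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sub}[2]{\varepsilon_{#1\to #2}}

\begin{document}

\title{Uniform Vanishing for the Dual Hodge Bundle on $\cms_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every positive tensor power of the dual Hodge bundle on $\cms_g$ has no cohomology in degrees below $(3g-1)/2$. The range does not depend on the power, and it is more than twice the range of Harer stability. Equivalently, holomorphic $k$-forms on $\cms_{g,n}$, for any $k>0$ and any $n$, come from spaces with at most $k-(3g-1)/2$ markings. The proof rests on a relation satisfied by holomorphic forms along a nonseparating node.
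\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\E$ be the Hodge bundle on the moduli stack $\cms_g$ of stable complex curves of genus $g\geq2$. The groups
\[
H^p\bigl(\cms_g,(\E^\vee)^{\otimes n}\bigr)
\]
can be read in two ways. They are the coherent cohomology of the duals of a family of nef bundles that are not ample. After complex conjugation, they are also the spaces of holomorphic $(p+n)$-forms on $\cms_{g,n}$, taken modulo forms that come from fewer markings. This paper asks how large $p$ must be, in terms of $g$ alone, for one of these groups to be nonzero.

Holomorphic forms on $\cms_{g,n}$ have mostly been studied one total degree $k=p+n$ at a time, by the inductive method of Arbarello and Cornalba \cite{AC98}; see \cite{BF06,CLP24,F23}. The most complete published statement of this kind is due to Canning, Larson, Payne and Willwacher, who also describe the nonzero spaces.

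\begin{thm}[{\cite[Theorem~1.1]{CLPW25}}]
Let $0<k\leq18$. Then $H^{k,0}(\cms_{g,n})=0$ unless $g=1$ and $k\in\{11,15,17\}$, or $g=2$ and $k=17$.
\end{thm}

\noindent They also treat all degrees in genus $1$ and $2$. In higher genus the base cases of the induction come from unirationality, and so they run out as $n$ grows.

\subsection{Statement of Theorems}

Our main theorem holds for all $n$ at once.

\begin{thm}\label{thm:tensor}
Let $g\geq2$ and $(p,n)\neq(0,0)$. Then
\[
H^p\bigl(\cms_g,(\E^\vee)^{\otimes n}\bigr)=0\qquad\text{for } p<\frac{3g-1}{2}.
\]
\end{thm}

\noindent The same vanishing follows for every Schur functor of $\E^\vee$. For exterior powers the range is larger, and we need this refinement to prove Theorem~\ref{thm:tensor}.

\begin{thm}\label{thm:wedge}
Let $g\geq2$ and $(p,n)\neq(0,0)$. Then
\[
H^p\Bigl(\cms_g,\textstyle\bigwedge^n\E^\vee\Bigr)=0\qquad\text{for } p<\dfrac{3g+n}{2}.
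\]
\end{thm}

By Lemma~\ref{lem:coherent}, Theorem~\ref{thm:tensor} bounds the number of markings needed to produce all forms of a given degree.

\begin{cor}
Let $g\geq2$ and $k>0$. Then $H^{k,0}(\cms_{g,n})$ is spanned by forgetful pullbacks from the spaces $\cms_{g,m}$ with $m\leq k-(3g-1)/2$.
\end{cor}

As a by-product, the lemmas used in the proof give the two vanishing statements in genus $3$ conjectured in \cite{CLPW25}. We record this in Section~\ref{sec:three}.

\subsection{Stable ranges}
Harer stability \cite{H85}, the Madsen--Weiss theorem \cite{MW07} and Looijenga's computation with symplectic coefficients \cite{L96} give vanishing when $p+n$ is at most about $2g/3$; compare \cite[Section~3]{CLP24}. Miller, Patzt, Petersen and Randal-Williams proved that twisted stability holds in a linear range independent of the coefficients \cite{MPPR}. A stability theorem that includes trivial coefficients cannot pass slope $2/3$. Theorem~\ref{thm:tensor} has slope $3/2$ and is uniform in the coefficients, but it concerns only the extreme Hodge type.

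\subsection{Degenerating a form}
The framework is that of \cite{AC98}. By Harer's theorem on the virtual cohomological dimension \cite{H86}, a form with $p\leq2g-2$ is nonzero somewhere on the boundary. We then induct on the genus. The substitution maps we use are the $\mathbf{FA}$-module structure of \cite{CLPW25}, and the projectors are those of \cite{PTY21}.

The difficulty is that restriction to the boundary may lower $g$ without lowering $p$ enough. The restriction to a nonseparating node may involve two, one or none of the branch points, and only the first case is harmless. A marking that approaches the node along either branch reaches the same stable curve. We show that this forces the form to be totally symmetric in the second case, and to have no markings in the third (Proposition~\ref{prop:loop}). The constraint is analogous to the one that the Siegel $\Phi$-operator imposes on vector-valued modular forms; compare \cite{W83}.

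A totally symmetric form has at most $g$ markings, which limits how often the second case can occur. In the third case the form either splits along a separating node or extends to every higher genus, and the latter contradicts stability. One more obstacle comes from cusp forms on elliptic tails. We remove it by letting two tails collide and using what is known in genus $2$.

\subsection{On the problem of the optimal range}
Theorem~\ref{thm:tensor} is sharp for $g=2$. We do not know whether it is sharp in any higher genus. Harer's theorem suggests the range $p<2g-1$, and we fall short of it. Our argument does not exclude long chains of totally symmetric restrictions, or forms that restrict to a product of many forms of genus $2$. It says nothing about the other Hodge types.

\section{Primitive forms}

In this section we split holomorphic forms according to the markings they involve, and we collect the facts needed in low genus.

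For a finite set $A$, write $\Omega(g,A)=\bigoplus_kH^{k,0}(\cms_{g,A})$. Holomorphic forms on a smooth proper Deligne--Mumford stack inject into the cohomology of any dense open substack, and they satisfy the K\"unneth formula. Pullback along the map $\pi_i$ forgetting $i\in A$ is injective, so we regard $\Omega(g,A\setminus i)$ as a subspace of $\Omega(g,A)$. Its elements are said to be \emph{independent of $i$}. For $j\neq i$, let
\[
\sub{i}{j}:\Omega(g,A)\to\Omega(g,A\setminus i)
\]
be pullback along the section of $\pi_i$ given by the marking $j$.

For $g\geq2$, let $K_i$ be the first Chern class of the relative dualizing sheaf of $\pi_i$, and set
\[
\tau_i\omega=\frac{1}{2g-2}\,\pi_{i*}(K_i\cdot\omega).
\]
This is a projector onto $\Omega(g,A\setminus i)$. To describe it, choose a smooth variety $Y$, \'etale over $\sM_g$, whose family of curves has sections $s_1,\ldots,s_{2g-2}$ adding up to a relative canonical divisor. Over $Y$ we have
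\begin{equation}\label{eq:average}
\tau_i\omega=\frac{1}{2g-2}\sum_{l}\omega|_{x_i=s_l},
\end{equation}
where $x_i$ is the $i$-th marked point. Indeed, both sides extend to a smooth compactification and have the same cohomology class. Hence $\tau_i$ commutes with every $\tau_j$, and with $\sub{j}{l}$ for $j,l\neq i$.

\begin{defn}
Let $g\geq2$. A form $\omega\in\Omega(g,A)$ is \emph{primitive} if $\tau_i\omega=0$ for all $i\in A$. We write $P(g,A)$ for the space of primitive forms, and $P^p(g,A)$ for those of degree $p+|A|$.
\end{defn}

The commuting projectors give a decomposition
\begin{equation}\label{eq:split}
\Omega(g,A)=\bigoplus_{T\subset A}P(g,T).
\end{equation}

In genus $1$ we always have an extra marking $a$, which serves as the origin. We set $\tau_i=\sub{i}{a}$ on $\Omega(1,A\cup a)$, and we define $P^p(1,A)$ to be the space of forms of degree $p+|A|$ killed by all $\tau_i$ with $i\in A$. The analogue of \eqref{eq:split} holds.

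\begin{thm}\label{thm:low}
Let $\omega\in P^p(g,A)$ be nonconstant.
\begin{enumerate}
\item[(i)] If $g=1$, then $p=1$, $|A|\geq10$, and $\omega$ is alternating in $A$.
\item[(ii)] If $g=2$, then $p=3$, $|A|$ is even, and $|A|\geq13$.
\item[(iii)] If $g=3$, then $|A|\geq15$.
\end{enumerate}
\end{thm}

\noindent Part (i) is \cite[Proposition~2.2]{CLP24}. The first two assertions of (ii) are proved in \cite[Section~3]{CLPW25}. The remaining bounds follow from the rationality of $\sM_{2,n}$ for $n\leq12$ and of $\sM_{3,n}$ for $n\leq14$ \cite{CF07}.

We say that $\omega$ is \emph{symmetric in $I\subset A$} if it is invariant under all permutations of $I$. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lem}\label{lem:coherent}
For $g\geq2$, the complex conjugate of $P^p(g,A)$ is isomorphic to $H^p(\cms_g,(\E^\vee)^{\otimes A})$. The isomorphism intertwines the actions of the symmetric group up to the sign character.
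\end{lem}

\begin{lem}\label{lem:rank}
Let $g\geq2$ and let $\omega\in P^p(g,A)$ be nonzero and symmetric in $I$. Then $|I|\leq g$. If $g\geq3$ and $|I|\geq g-1$, then $p\geq3g-4$.
\end{lem}

\section{Restriction to the boundary}

Here we determine which components can occur when a primitive form is restricted to a boundary stratum. Throughout the section, $g\geq3$.

\subsection{Two identities}
Let $\Gamma$ be a stable graph of genus $g$ without legs, in which every vertex either has genus at least $2$ or is a leaf of genus $1$. The half-edge at such a leaf is its origin. A \emph{placement} is a map $\varphi$ from $A$ to the vertices of $\Gamma$. It defines a gluing map to $\cms_{g,A}$, and we write $\omega_\varphi$ for the pullback of $\omega\in\Omega(g,A)$. Apply the projectors $\tau_i$, $i\in A$, each at its own vertex. This splits $\omega_\varphi$ into \emph{$T$-components}, $T\subset A$. The $T$-component is killed by $\tau_i$ for $i\in T$ and is independent of the other elements of $A$.

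Fix $i\in A$ and a placement $\varphi$ of $A\setminus i$. Let $\omega_v$ be the pullback of $\omega$ for the placement that extends $\varphi$ by sending $i$ to the vertex $v$.

\begin{lem}
For every edge, with half-edges $a$ at $v$ and $b$ at $w$, we have
\begin{equation}\label{eq:node}
\sub{i}{a}\,\omega_v=\sub{i}{b}\,\omega_w.
\end{equation}
Moreover,
\begin{equation}\label{eq:trace}
(2g-2)(\tau_i\omega)_\varphi=\sum_v\Bigl((2g_v-2)\,\tau_i\omega_v+\sum_{a\text{ at }v}\sub{i}{a}\,\omega_v\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Both sides of \eqref{eq:node} are the pullback of $\omega$ along the map that inserts, at the given node, a rational component carrying $i$.

For \eqref{eq:trace}, pull back the universal curve $\pi_i$ along the gluing map of $\varphi$. Its normalization has one component for each $v$. On that component the dualizing sheaf becomes the dualizing sheaf of $v$ twisted by the half-edges at $v$. Now apply base change and the projection formula. If $g_v=1$, the dualizing sheaf of $v$ is trivial on the generic fiber. Its contribution is then a holomorphic form whose class vanishes on a dense open set, so it is zero.
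\end{proof}

\begin{lem}\label{lem:top}
Let $\omega\in P(g,A)$. If $\omega_\varphi\neq0$ for some placement $\varphi$ on $\Gamma$, then $\omega_{\varphi'}$ has a nonzero $A$-component for some placement $\varphi'$ on $\Gamma$.
\end{lem}

\begin{proof}
Among all placements, choose a nonzero $T$-component with $|T|$ maximal, and suppose that $i\in A\setminus T$. Keep the other markings in place, and let $u_v$ be the $T$-component of $\omega_v$.

The operators $\tau_i$ and $\sub{i}{a}$ commute with $\tau_j$ for $j\in A\setminus i$. So only the $T$- and $(T\cup i)$-components of $\omega_v$ contribute to the $T$-components of $\tau_i\omega_v$ and $\sub{i}{a}\omega_v$. The $(T\cup i)$-components vanish by maximality. Thus \eqref{eq:node} shows that all the $u_v$ equal a single form $u\neq0$, and \eqref{eq:trace} gives $(2g-2)u=0$. This is a contradiction, so $T=A$.
\end{proof}

Write $\xi_0$ for the gluing map $\cms_{g-1,A\cup\{a,b\}}\to\cms_{g,A}$. For $S\subset A$, write $\xi_S$ for the gluing map that attaches an elliptic tail carrying the markings $S$ to a curve of genus $g-1$.

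\begin{lem}\label{lem:stable}
Let $B\subset A$. The forms $\omega\in\Omega(g,A)$ with $\xi_0^*\omega=0$ and $\xi_S^*\omega=0$ for all $S\subset A\setminus B$ form a subspace preserved by every $\tau_i$.
\end{lem}

\begin{proof}
By \eqref{eq:trace}, $\xi_0^*\tau_i\omega$ is a linear function of $\xi_0^*\omega$. For an elliptic tail, the term of \eqref{eq:trace} involving $\tau_i$ on the tail has coefficient zero, and \eqref{eq:node} moves the other term on the tail to the genus $g-1$ side. Hence $\xi_S^*\tau_i\omega$ is a linear function of $\xi_{S\setminus i}^*\omega$.
\end{proof}

\subsection{Nonseparating nodes}
Let $\omega\in P^p(g,A)$. The form $\xi_0^*\omega$ is invariant under exchanging $a$ and $b$, so its $A$-component is
\[
\eta_0+\eta_1(a)+\eta_1(b)+\eta_2,
\]
where
\[
\eta_0\in P^p(g-1,A),\qquad\eta_1(a)\in P^{p-1}(g-1,A\cup a),\qquad\eta_2\in P^{p-2}(g-1,A\cup\{a,b\}).
\]

\begin{prop}\label{prop:loop}
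\text{}
\begin{enumerate}
\item[(i)] If $\eta_2=0$, then $\eta_1(a)$ is symmetric in all of $A\cup a$.
\item[(ii)] If $\eta_2=\eta_1=0$ and $A\neq\emptyset$, then $\xi_0^*\omega=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $i\in A$ and take the $(A\setminus i)$-component of \eqref{eq:node}. The part of $\xi_0^*\omega$ that is independent of $i$ contributes equally to both sides. When $\eta_2=0$ we are left with
\[
\sub{i}{a}\bigl(\eta_0+\eta_1(a)+\eta_1(b)\bigr)=\sub{i}{b}\bigl(\eta_0+\eta_1(a)+\eta_1(b)\bigr).
\]
On the left, the first two terms are independent of $b$, and the third is primitive in both $a$ and $b$. The right side is similar. Therefore $\sub{i}{a}\eta_1(b)=\sub{i}{b}\eta_1(a)$. This says that $\eta_1(a)$ is invariant under the transposition of $i$ and $a$. These transpositions generate the symmetric group of $A\cup a$, which proves (i).

If also $\eta_1=0$, then $\sub{i}{a}\eta_0=\sub{i}{b}\eta_0$. The left side is killed by $\tau_a$ and the right side is fixed by it, so both vanish. Since $\sub{i}{a}\eta_0$ is $\eta_0$ with one marking renamed, $\eta_0=0$. Lemma~\ref{lem:top} now gives (ii).
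\end{proof}

\subsection{Separating nodes}
Let $\V$ be the local system on $\sM_g$ with fiber $H^1(C,\C)$, and let $\sC\to\sM_g$ be the universal curve.

\begin{lem}\label{lem:harer}
Let $\omega\in P^p(g,A)$ be nonzero. Suppose that $\omega$ restricts to zero on every boundary divisor lying over $\cms_g\setminus\sM_g$. Then $H^p_c(\sM_g,\V^{\otimes A})\neq0$. In particular, $p\geq2g-1$.
\end{lem}

\begin{proof}
Put $k=p+|A|$. The complement of these divisors is $\sM^{rt}_{g,A}$. By purity \cite[Lemma~2.6]{AC98}, the class of $\omega$ comes from $H^k_c(\sM_{g,A}^{rt})$. The form $\omega$ descends along the proper birational map from $\sM^{rt}_{g,A}$ to the fiber power $\sC^A$. Its class there is nonzero and, by pushforward, comes from $H^k_c(\sC^A)$.

The relative K\"unneth projectors of \cite[Section~5]{PTY21}, built from the canonical class, act compatibly on $H^k_c(\sC^A)$ and $H^k(\sC^A)$. Integration over a fiber kills $\omega$ by Hodge type. So in each factor the projector onto $H^2$ kills $\omega$, and the projector onto $H^0$ sends it to $\tau_i\omega=0$. Hence the class of $\omega$ comes from the summand $H^p_c(\sM_g,\V^{\otimes A})$.

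This group is dual to $H^{6g-6-p}(\sM_g,\V^{\otimes A})$, which vanishes if $6g-6-p>4g-5$ \cite{H86}.
\end{proof}

We will use the following observation twice.
\begin{enumerate}
\item[($*$)] If $\xi_0^*\omega=0$, then no K\"unneth component of $\omega_\varphi$ has degree $0$ at a vertex.
\end{enumerate}
Indeed, the part of degree $0$ at $v$ is obtained by restricting to any point of the moduli space at $v$, and we may choose a curve with a nonseparating node.

Now take $\Gamma$ with two vertices of genera $g_1,g_2$, joined by an edge with half-edges $a_1,a_2$. A placement is a decomposition $A=A_1\sqcup A_2$. The $A$-component of $\omega_\varphi$, for $\omega\in P^p(g,A)$, is a sum of \emph{terms} in the spaces
\begin{equation}\label{eq:term}
P^{p_1}(g_1,A_1\cup R_1)\otimes P^{p_2}(g_2,A_2\cup R_2),\qquad p=p_1+p_2+|R_1|+|R_2|.
\end{equation}
Here $R_\nu\subset\{a_\nu\}$, and $R_\nu=\emptyset$ if $g_\nu=1$. A \emph{factor} of a nonzero term is a nonzero form obtained by applying a linear functional to the other side of the tensor product. Lemmas~\ref{lem:top} and~\ref{lem:harer}, together with ($*$), give the following.

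\begin{prop}\label{prop:sep}
Let $\omega\in P^p(g,A)$ be nonzero, with $\xi_0^*\omega=0$ and $p\leq2g-2$. Then $\omega$ has a nonzero term \eqref{eq:term}, and its factors are nonconstant.
\end{prop}

\section{Exterior powers}

In this section we prove Theorem~\ref{thm:wedge}. By Lemma~\ref{lem:coherent}, it is the case $I=A$ of a statement better suited to induction.

\begin{thm}\label{thm:sym}
Let $g\geq1$ and let $\omega\in P^p(g,A)$ be nonconstant and symmetric in $I\subset A$. Then
\begin{equation}\label{eq:main}
4p+|A\setminus I|\geq6g+2|I|.
\end{equation}
\end{thm}

The proof uses one more proposition, which we state now and prove in Section~\ref{sec:extend}.

\begin{prop}\label{prop:additive}
Let $g\geq3$ and $0<k\leq2g-2$, and let $\omega$ be a holomorphic $k$-form on $\cms_g$. Suppose that
\begin{enumerate}
\item[(i)] $\xi_0^*\omega$ is pulled back from $\cms_{g-1}$, and
\item[(ii)] for each $h$, the pullback of $\omega$ to $\cms_{h,1}\times\cms_{g-h,1}$ has the form $\alpha\otimes1+1\otimes\beta$.
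\end{enumerate}
Then $\omega=0$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:sym}}
We use induction on $g$, and put $t=|A\setminus I|$.

\textbf{Low genus.} For $g=1$, Theorem~\ref{thm:low} gives $p=1$, $|I|\leq1$ and $t\geq9$. For $g=2$, Theorem~\ref{thm:low} and Lemma~\ref{lem:rank} give $p=3$, $|I|\leq2$ and $t\geq11$. In both cases \eqref{eq:main} holds. From now on $g\geq3$.

\textbf{The case $p\geq2g-1$.} If $|I|\leq g-2$, then $4p\geq8g-4\geq6g+2|I|$. Otherwise $|I|$ is $g-1$ or $g$. For $g\geq4$, Lemma~\ref{lem:rank} gives $4p\geq12g-16\geq8g$. For $g=3$ we have $t\geq12$, so $4p+t\geq32$. Thus \eqref{eq:main} holds, and we may assume $p\leq2g-2$.

\textbf{The case $\eta_2\neq0$.} The form $\eta_2$ is symmetric in $I$ and has $t+2$ other markings. By induction,
\[
4(p-2)+t+2\geq6(g-1)+2|I|,
\]
which is \eqref{eq:main}.

\textbf{The case $\eta_2=0$, $\eta_1\neq0$.} By Proposition~\ref{prop:loop}, $\eta_1$ is symmetric in all of its $|A|+1$ markings. By induction,
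\[
4(p-1)\geq6(g-1)+2(|A|+1).
\]
Hence $4p\geq6g+2|A|$, which implies \eqref{eq:main}.

\textbf{The case $\eta_2=\eta_1=0$.} We claim that $\omega$ has a nonzero term \eqref{eq:term} with nonconstant factors. If $A\neq\emptyset$, this follows from Propositions~\ref{prop:loop} and~\ref{prop:sep}. If $A=\emptyset$, then $\xi_0^*\omega=\eta_0$, so hypothesis (i) of Proposition~\ref{prop:additive} holds. Hypothesis (ii) must therefore fail, and this gives the required term.

The factors of the term are symmetric in $I_\nu=I\cap A_\nu$. By induction,
\[
4p_\nu+|A_\nu\setminus I|+|R_\nu|\geq6g_\nu+2|I_\nu|\qquad(\nu=1,2).
\]
Adding these inequalities and using $p=p_1+p_2+|R_1|+|R_2|$ gives \eqref{eq:main}.\qed

\subsection{Extension to higher genus}\label{sec:extend}

\begin{proof}[Proof of Proposition~\ref{prop:additive}]
We place $\omega$ in a compatible family of forms, one in each genus.

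\textbf{Lower genus.} For $2\leq h<g$, pull $\omega$ back along the map $\cms_{h,2(g-h)}\to\cms_g$ that glues the markings in pairs. By (i), the result is independent of the first pair. By symmetry it is independent of every pair, so it comes from a form $\omega_h$ on $\cms_h$. We have $\omega_2=0$ by Theorem~\ref{thm:low}. Put $\omega_g=\omega$ and $\omega_0=\omega_1=0$.

For a stable graph $\Gamma$ whose vertices have genus at most $g$, let $\omega_\Gamma$ be the sum over the vertices $v$ of the pullbacks of $\omega_{g_v}$ to $\cms_\Gamma$. We claim that for every stable graph $\Gamma$ of genus $h$, where $2\leq h\leq g$,
\begin{equation}\label{eq:additive}
\xi_\Gamma^*\omega_h=\omega_\Gamma.
\end{equation}
Gluing commutes with forgetting markings, so it suffices to treat graphs with one edge and no legs. For a loop, \eqref{eq:additive} holds by construction.

Consider a separating edge with $h=g$, and write the pullback as $\alpha\otimes1+1\otimes\beta$ on $\cms_{h',1}\times\cms_{g-h',1}$. If $h'=1$, then $\alpha=0$ by Theorem~\ref{thm:low}. Otherwise, $\alpha$ is the pullback of $\omega$ along the map that attaches a fixed irreducible rational curve with $g-h'$ nodes. This map factors through $\cms_{h',2(g-h')}$, so $\alpha$ is the pullback of $\omega_{h'}$. The same applies to $\beta$. For $h<g$, pull back the identity just proved along the map that glues $g-h$ pairs of points on one side of the node. This proves the claim.

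\textbf{Higher genus.} Let $G>g$, and suppose that forms $\omega_h$ satisfying \eqref{eq:additive} have been constructed for all $h<G$. Consider the complex
\[
H^k(\cms_G)\to\bigoplus_{|E(\Gamma)|=1}H^k(\cms_\Gamma)^{\mathrm{Aut}\,\Gamma}\to\bigoplus_{|E(\Gamma)|=2}\bigl(H^k(\cms_\Gamma)\otimes\det E(\Gamma)\bigr)^{\mathrm{Aut}\,\Gamma}.
\]
Its middle cohomology is $\mathrm{Gr}^W_kH^{k+1}_c(\sM_G)$ by Deligne's weight spectral sequence; see \cite{GK98} and \cite[Section~2]{PW21}. This group vanishes by \cite{H86}, since $k+1\leq2G-2$.

The vertices of a one-edge graph of genus $G$ have genus less than $G$, so the forms $\omega_\Gamma$ define an element of the middle term. It is a cocycle, because by \eqref{eq:additive} both of its pullbacks to a two-edge graph $\Gamma'$ equal $\omega_{\Gamma'}$. It therefore comes from $H^k(\cms_G)$. Taking the $(k,0)$ part gives a form $\omega_G$ satisfying \eqref{eq:additive}.

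\textbf{Conclusion.} For large $G$, the group $H^k(\sM_G)$ is spanned by polynomials in the $\kappa$ classes \cite{H85,MW07}. It has no nonzero class of type $(k,0)$, so $\omega_G=0$. Since $\xi_0^*\omega_h$ is the pullback of $\omega_{h-1}$ for every $h$, descending induction gives $\omega=0$.
\end{proof}

\section{Tensor powers}

We now prove Theorem~\ref{thm:tensor}. By Lemma~\ref{lem:coherent}, we must show that a nonconstant $\omega\in P^p(g,A)$ with $g\geq2$ satisfies $2p\geq3g-1$. The induction reduces this to forms that vanish on the divisor of nonseparating nodes.

\begin{prop}\label{prop:ct}
Let $g\geq3$ and let $\omega\in P^p(g,A)$ be nonzero, with $\xi_0^*\omega=0$. Then $2p\geq3g-1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
For $g=2$ we have $p=3$. Let $g\geq3$. If $A=\emptyset$, apply Theorem~\ref{thm:sym}. If $\eta_2\neq0$, induction gives $2(p-2)\geq3(g-1)-1$, so $2p\geq3g$. If $\eta_2=0$ and $\eta_1\neq0$, then $\eta_1$ is totally symmetric, and Theorem~\ref{thm:sym} gives
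\[
2(p-1)\geq3(g-1)+|A|+1,
\]
so again $2p\geq3g$. In the remaining case $\xi_0^*\omega=0$ by Proposition~\ref{prop:loop}, and Proposition~\ref{prop:ct} applies.
\end{proof}

The rest of this section proves Proposition~\ref{prop:ct}. A factor of genus $g_\nu\geq2$ with $p_\nu\geq2g_\nu-1$ satisfies $2p_\nu\geq3g_\nu$, but an elliptic factor misses this inequality by one. We must show that these losses do not accumulate.

\subsection{Forms with few elliptic tails}

\begin{lem}\label{lem:few}
Let $g\geq3$, let $\omega\in P^p(g,A)$ be nonzero, and let $B\subset A$. Suppose that $\xi_0^*\omega=0$ and that $\xi_S^*\omega=0$ for all $S\subset A\setminus B$. Then $2p+|B|\geq3g$.
\end{lem}

\begin{proof}
We use induction on $g$. The inequality is clear if $p\geq2g-1$. Otherwise Proposition~\ref{prop:sep} provides a nonzero term \eqref{eq:term} with nonconstant factors. Put $B_\nu=(B\cap A_\nu)\cup R_\nu$. It suffices to show that
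\[
2p_\nu+|B_\nu|\geq3g_\nu\qquad(\nu=1,2),
\]
since the sum of these inequalities implies the lemma.

If $g_\nu=1$, then $p_\nu=1$ and $\xi_{A_\nu}^*\omega\neq0$. So $A_\nu$ meets $B$, and the inequality holds. If $g_\nu=2$, then $p_\nu=3$.

Suppose that $g_\nu\geq3$. Gluing maps commute. Hence, on the $\nu$-th side, $\omega_\varphi$ is killed by $\xi_0^*$ and by $\xi_S^*$ for all $S\subset A_\nu\setminus B$. By Lemma~\ref{lem:stable}, its primitive components on that side have the same property. So a factor on that side satisfies the hypotheses of the lemma with the subset $B_\nu$, and induction applies.
\end{proof}

\subsection{Collision of elliptic tails}

\begin{proof}[Proof of Proposition~\ref{prop:ct}]
For $0\leq j\leq g-2$, let $\Gamma_j$ be the graph with a central vertex of genus $g-j$ and $j$ leaves of genus $1$. Let $b_1,\ldots,b_j$ be the half-edges at the center. Choose the largest $j\leq g-2$ such that $\omega_\varphi\neq0$ for some placement on $\Gamma_j$. By Lemma~\ref{lem:top}, we may assume that the $A$-component $f$ of $\omega_\varphi$ is nonzero.

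Let $S_1,\ldots,S_j$ be the sets of markings on the leaves, and let $A'$ be the set at the center. By ($*$) each $S_l$ is nonempty, and
\[
f\in P^1(1,S_1)\otimes\cdots\otimes P^1(1,S_j)\otimes\Omega(g-j,A'\cup\{b_1,\ldots,b_j\}).
\]

\textbf{The form $f$ vanishes when two tails collide.} Let $l\neq m$, and put $S=S_l\cup S_m$. The form $\sub{b_l}{b_m}\omega_\varphi$ is the restriction of $\omega$ to a stratum where the two tails meet a common rational component. That stratum lies in the divisor of curves with a tail of genus $2$ carrying $S$. Thus $\sub{b_l}{b_m}f$ is obtained, on this tail, from forms of degree $|S|+2$ on $\cms_{2,S\cup c}$, where $c$ is the node.

By \eqref{eq:split} and Theorem~\ref{thm:low}, such a form is a sum of pullbacks from subsets of $S\cup c$ with $|S|-1$ elements. Each summand is independent of some $i\in S$. Its restriction therefore has no component in $P^1(1,S_l)\otimes P^1(1,S_m)$. We conclude that
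\[
\sub{b_l}{b_m}f=0.
\]

\textbf{The form $f$ involves all but at most one attaching point.} Write $f=\sum_Tf_T$ using the projectors $\tau_{b_l}$, where $T\subset\{b_1,\ldots,b_j\}$. Choose $f_T\neq0$ with $|T|$ maximal. Suppose that two half-edges $b_l,b_m$ lie outside $T$. The operator $\sub{b_l}{b_m}$ commutes with the projectors at the other half-edges. So only the $f_{T'}$ with $T'\setminus\{b_l,b_m\}=T$ contribute to the part of $\sub{b_l}{b_m}f$ indexed by $T$. By maximality this part is $f_T$, which contradicts the previous step. Hence $|T|\geq j-1$.

\textbf{The count.} Applying linear functionals to the elliptic factors of $f_T$, we obtain a nonzero form
\[
u\in P^{p_0}(g-j,A'\cup T),\qquad p=p_0+j+|T|.
\]
It is nonconstant by ($*$). We claim that $2p_0+|T|\geq3(g-j)$. If $g-j=2$, then $p_0=3$ and the claim holds. If $g-j\geq3$, then $\omega$ vanishes for every placement on $\Gamma_{j+1}$. So at the central vertex, $\omega_\varphi$ is killed by $\xi_0^*$ and by $\xi_S^*$ for all $S\subset A'$. By Lemma~\ref{lem:stable} the same is true of $u$, and Lemma~\ref{lem:few} with $B=T$ proves the claim. Therefore
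\[
2p=(2p_0+|T|)+2j+|T|\geq3(g-j)+2j+(j-1)=3g-1.\qedhere
\]
\end{proof}

\section{Genus 3}\label{sec:three}

In this section we apply the same lemmas in genus $3$, where parity gives slightly more.

\begin{prop}
For $0<k\leq20$ and all $n$, we have $H^{k,0}(\cms_{3,n})=0$.
\end{prop}

\begin{proof}
Suppose that $\omega\in P^p(3,A)$ is nonconstant, with $p+|A|\leq20$. By Theorem~\ref{thm:low}, $|A|\geq15$. So either $p\leq4$, or $p=5$ and $|A|=15$.

A nonzero $\eta_2$ would have $p-2=3$ and an even number of markings, so $\eta_2=0$. Then $\eta_1$ is symmetric in more than two markings, and it vanishes by Lemma~\ref{lem:rank}. Hence $\xi_0^*\omega=0$ by Proposition~\ref{prop:loop}. A nonzero term \eqref{eq:term} would have nonconstant factors, with at least $10$ markings on the elliptic side and at least $12$ on the other. This is impossible. By Lemmas~\ref{lem:top} and~\ref{lem:harer}, $H_c^p(\sM_3,\V^{\otimes A})\neq0$, and so $p=5$ and $|A|=15$.

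But $H^5_c(\sM_3,\V^{\otimes15})=0$. The nonhyperelliptic locus is smooth of dimension $6$ with affine coarse space, so it has no compactly supported cohomology in degree $5$. The hyperelliptic locus contributes nothing, because the involution acts on $\V^{\otimes15}$ by $-1$.
\end{proof}

\begin{rem}
The cases $(k,n)=(19,15)$ and $(20,16)$ are the conjecture stated in the introduction of \cite{CLPW25}. They are the hypotheses under which \cite{CLPW25} and \cite{F23} determine the holomorphic forms of degrees $19$ and $20$ in every genus.
\end{rem}

\appendix

\section{Details on primitive forms}\label{app}

In this appendix we supply the proofs of Lemmas~\ref{lem:coherent} and~\ref{lem:rank}.

\subsection{Coherent cohomology}

\begin{proof}[Proof of Lemma~\ref{lem:coherent}]
For the universal curve $\pi_i$ we have $\pi_{i*}\sO=\sO$, and $R^1\pi_{i*}\sO$ is the pullback of $\E^\vee$. Cup product with $K_i/(2g-2)$, followed by the trace map, splits $\sO\to R\pi_{i*}\sO$. Thus $R\pi_{i*}\sO\cong\sO\oplus\E^\vee[-1]$. Iterating with the projection formula, we find
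\[
H^k(\cms_{g,A},\sO)\cong\bigoplus_{T\subset A}H^{k-|T|}\bigl(\cms_g,(\E^\vee)^{\otimes T}\bigr).
\]
The projection to the summand $T=A$ is the edge map of the Leray spectral sequence for $\cms_{g,A}\to\cms_g$. It is surjective, and it kills all forgetful pullbacks.

Now $H^k(\cms_{g,A},\sO)$ is the conjugate of $H^{k,0}(\cms_{g,A})$. So the conjugate of $P^p(g,A)$ surjects onto $H^p(\cms_g,(\E^\vee)^{\otimes A})$. Comparing with \eqref{eq:split}, induction on $|A|$ shows that the dimensions agree. The top direct image of $\sO$ is identified with $(\E^\vee)^{\otimes A}$ by a cup product of classes of degree $1$, which accounts for the sign.
\end{proof}

\subsection{Leading terms}
The linear algebra in the next proof is a small case of Kostant's theorem on Lie algebra cohomology \cite{K61}. We verify it directly.

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Work on the fiber power $\sC^A$ over the base $Y$ of \eqref{eq:average}. Filter holomorphic forms of degree $k=p+|A|$ by their degree along $Y$. A form in the $m$-th step of the filtration has a leading term in
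\[
\bigoplus_{|T|=k-m}H^0\bigl(Y,\Omega^m_Y\otimes\E^{\otimes T}\bigr).
\]
By \eqref{eq:average}, $\tau_i$ preserves the filtration. On leading terms it deletes the summands with $i\in T$ and fixes the others. So the first nonzero leading term of the primitive form $\omega$ has $T=A$. It is a section
\[
0\neq s\in H^0\bigl(Y,\Omega_Y^p\otimes\E^{\otimes A}\bigr).
\]
Since $\omega$ is symmetric in $I$, the section $s$ is alternating in $I$. Hence $|I|\leq g$.

Now let $g\geq3$. After shrinking $I$, we may assume $|I|=g-1$. The integral of $\omega$ over a locally constant product of $1$-cycles is a closed $p$-form on $Y$, and it equals the pairing of $s$ with that cycle. So $s$ is closed for the Gauss--Manin connection on $\V^{\otimes A}$. Passing to the Hodge graded pieces, we see that $s$ is killed by the Higgs field in each tensor factor separately.

Choose a nonhyperelliptic curve $C$ at which $s\neq0$. Put $E=H^0(C,\omega_C)$ and $W=H^0(C,\omega_C^2)$. Then $W$ is the cotangent space of $Y$, and up to a nonzero constant the Higgs field is given by multiplication $E\otimes E\to W$. Apply suitable linear functionals to the factors outside $I$. This gives a nonzero element of $\bigwedge^pW\otimes\bigwedge^{g-1}E$ killed by the Higgs field.

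Identify $\bigwedge^{g-1}E$ with $E^\vee$, and regard this element as a linear map $\sigma:E\to\bigwedge^pW$. The condition on the Higgs field becomes
\[
(xy)\wedge\sigma(z)=(zy)\wedge\sigma(x)\qquad\text{for all }x,y,z\in E.
\]
Therefore the expression $(xy)\wedge(uv)\wedge\sigma(z)$ is symmetric in $x,y,z$ and also in $u,v,z$. So it is symmetric in all five variables. It also changes sign when $(x,y)$ is exchanged with $(u,v)$, so it vanishes.

By Max Noether's theorem the products $xy$ span $W$. Hence $\bigwedge^2W\wedge\sigma(z)=0$ for all $z$. Since $\sigma\neq0$ and $\dim W=3g-3$, this forces $p\geq3g-4$.
\end{proof}

\end{document}
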